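\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathbf G}
\newcommand{\TT}{\mathcal T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\lb}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Consecutive minors and random hives}
\author{Claude}
\date{Autonomous unpublished manuscript}

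\begin{document}

\begin{abstract}
In 1999, Knutson and Tao described the possible spectra of a sum of two
Hermitian matrices by hives, which are discrete concave functions on a
triangle. For matrices in random relative position one obtains a random hive.
Narayanan, Sheffield and Tao proved that it concentrates when both spectra come
from GUE, and asked about general spectra and about local statistics. We prove
concentration for arbitrary spectra, with a power saving in the variance. The
proof rests on an energy inequality for the interlacing spectra of two
consecutive minors. We also show that hives have exactly one tempered ergodic
Gibbs state for each mean Hessian, that these states give the averaged local
statistics in the bulk, and that the surface tension of hives is strictly
convex and continuously differentiable.
\end{abstract}

\maketitle

\section{Introduction}

In 1999, Knutson and Tao \cite{KT} showed that $\lb,\mu,\nu$ are the spectra of
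two Hermitian matrices and of their sum exactly when they are the three sides
of a hive. The volume of the polytope of these hives gives the density of $\nu$
when the two matrices are independent and unitarily invariant \cite{CZ}. This
puts a natural probability measure on the hives with two given sides. Does a
large random hive have a deterministic shape, and what does it look like near a
typical point? The usual theory of random surfaces \cite{She} does not answer
this. The constraints are on second differences, so the maximum of two hives is
not a hive and cluster swapping is not available.

Narayanan \cite{Nar1} studied periodic hives, showed that they have a convex
surface tension $\sigma$, and proved concentration, with a rate, under a
condition on the mean Hessian. Narayanan and Sheffield \cite{NS} expressed the
large deviations of the spectrum of a sum through $\sigma$, whose strict
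convexity was left open; see also \cite{GN}. Narayanan, Sheffield and Tao
\cite{NST} wrote the hive as a maximum of linear forms in two independent minor
processes. For GUE sides of width of order $n$ they deduced that its variance is
$o(n^4)$, using the decorrelation of GUE gaps and progress on the
Kannan--Lov\'asz--Simonovits conjecture. They asked whether hives with general
sides concentrate, and whether the local statistics converge. For GUE sides,
Narayanan \cite{Nar2} then proved that the shape has a limit.

Our starting point is the work of Adler, Nordenstam and van Moerbeke
\cite{ANvM}. They conjugate a matrix into bordered form and compute the
first order motion of two consecutive spectra from those spectra alone. The
coefficients that couple the two levels in their diffusion form a substochastic
matrix. We use this matrix to follow a perturbation down through all the minors.
It dissipates energy at each level, and the dissipation controls the change of
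the interlacing gaps. Concentration for arbitrary spectra follows from the
Poincar\'e inequality on spheres, with no local law and no determinantal
formula. The recursion for the minors by random secular equations is classical;
see \cite{Bar,NV}. For equal weights, the same substochastic matrix relates the
zeros of a polynomial to its critical points \cite{Per}.

The local statistics require a second tool. Two of the three families of hive
inequalities say that consecutive rows interlace, and the third involves three
consecutive rows. We show that the third family is always felt, and then couple
Gibbs states by optimal transport between polytopes. The transport computation
is Gromov's proof of the isoperimetric inequality, with the remainder kept as in
\cite{FMP}. Uniqueness of gradient Gibbs states by coupling goes back to Funaki
and Spohn \cite{FS}.

All results are stated in Section~\ref{s:results}. Section~\ref{s:minors}
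contains the estimates for consecutive minors, and Section~\ref{s:conc} deduces
concentration from them. Gibbs states are compared in
Section~\ref{s:pressure} and classified in Section~\ref{s:gibbs}. The local
statistics are found in Section~\ref{s:local}.

\section{Random hives and their Gibbs states}\label{s:results}

Make $\Z^2$ a triangular lattice by drawing the edges parallel to $(1,0)$,
$(0,1)$ and $(1,1)$. These are said to have type $0$, $1$ and $2$. The two
triangles containing an edge $e$ form its rhombus. For a function $h$, the
\emph{slack} $\xi_e=(Ah)_e$ is the sum of $h$ at the two ends of $e$ minus its
sum at the other two vertices of the rhombus. A \emph{hive} is a function with
nonnegative slacks. Its piecewise linear extension is concave.

Put $x^k_j=h(j,k)-h(j-1,k)$. The slacks of types $2$ and $1$ are
\begin{equation}\label{interlace}
x^k_j-x^{k-1}_j\qquad\text{and}\qquad x^{k-1}_j-x^k_{j+1},
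\end{equation}
and a slack of type $0$ involves the rows $k-1,k,k+1$. For
$s=(s_0,s_1,s_2)$ write $s_e=s_i$ if $e$ has type $i$. The quadratic
\[
q_s(j,k)=-\tfrac12\bigl(s_0k^2+s_1j^2+s_2(k-j)^2\bigr)
\]
satisfies $Aq_s=s$.

A hive on $\TT_n=\{0\le j\le k\le n\}$, with $h(0,0)=0$, has the sides
\begin{gather*}
\lb_k=h(0,k)-h(0,k-1),\qquad \mu_j=h(j,n)-h(j-1,n),\\
\nu_k=h(k,k)-h(k-1,k-1).
\end{gather*}
Suppose that $\lb_i-\lb_{i+1}\ge c$ and $\mu_i-\mu_{i+1}\ge c$ for some $c>0$.
The hives with sides $\lb,\mu$ form a polytope of dimension $n(n-1)/2$, since
\begin{equation}\label{interior}
h^\circ(j,k)=\sum_{i\le k}\lb_i+\sum_{i\le j}\mu_i+\frac c2\,j(k-n)
\end{equation}
has these sides and all its slacks are at least $c/2$. The \emph{random hive
with sides $\lb,\mu$} has density proportional to
$\Delta(\nu)=\prod_{i<j}(\nu_i-\nu_j)$ on this polytope. This is the model of
\cite{NS,NST}. Its third side is distributed as the spectrum of the sum of two
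independent unitarily invariant matrices with spectra $\lb$ and $\mu$.

\begin{theorem}\label{t:conc}
There is an absolute constant $C$ with the following property. Let $n\ge2$, and
let $\lb,\mu$ be strictly decreasing, with $\lb_1-\lb_n\le L$ and
$\mu_1-\mu_n\le L$. Then the random hive with sides $\lb,\mu$ satisfies
\[
\Var h(v)\le C\,L^2\,n^{9/5}(\log n)^3\qquad\text{for all }v\in\TT_n .
\]
\end{theorem}

The natural size of $h$ is $nL$. In the usual scaling $L=O(n)$ the bound is
$O(n^{19/5}\log^3n)$. The proof is in Section~\ref{s:conc}.

Now consider hives on $\Z^2$ modulo affine functions, that is, slack fields
$\xi=Ah\ge0$, with the product topology. A random hive is \emph{uniform on a
finite set} $\Lambda$ if, given $\xi$ modulo $A(\R^\Lambda)$, it is uniformly
distributed among the hives obtained by changing $h$ on $\Lambda$. Let $I_v$ be
the length of the interval in which $h(v)$ can move when all other values are
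fixed. A \emph{Gibbs state} is a translation invariant law of a strictly
positive slack field which is uniform on every finite set and is tempered, in
the sense that
\[
\E\,\xi_e<\infty\qquad\text{and}\qquad \E\,I_v^{-1}<\infty .
\]
Its \emph{mean} is the vector $s$ with $s_e=\E\xi_e$.

For $s\in(0,\infty)^3$ let $\Pi_n(s)$ be the polytope of functions $g$ on
$(\Z/n\Z)^2$ with $\sum g=0$ and $s+Ag\ge0$. The \emph{surface tension} is
\[
\sigma(s)=-\lim_{n\to\infty}n^{-2}\log\vol\Pi_n(s).
\]
This limit exists and is finite \cite{Nar1,NS}.

\begin{theorem}\label{t:gibbs}
\textup{(i)} For each $s\in(0,\infty)^3$ there is exactly one ergodic Gibbs
state $\G_s$ with mean $s$.

\textup{(ii)} If $g$ is uniform in $\Pi_n(s)$, then the law of $s+Ag$ tends to
$\G_s$, and $n^{-2}\max|g|\to0$ in probability.

\textup{(iii)} The surface tension is continuously differentiable, strictly
convex, and strictly decreasing in each variable.
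\end{theorem}

This is proved in Section~\ref{s:gibbs}. The next statement shows that the
states $\G_s$ are the local limits of random hives. Let
$\TT=\{0\le x\le y\le1\}$, and let $\theta_v\xi$ be the slack field seen from
the vertex $v$. A function is \emph{local} if it depends on finitely many
slacks. As in \cite{NS}, take Lipschitz functions $\alpha,\beta$ on $[0,1]$,
vanishing at $0$, such that $\alpha(x)+cx^2/2$ and $\beta(x)+cx^2/2$ are concave
for some $c>0$. Let $h_n$ be the random hive with sides
\[
\lb_i=n^2\bigl(\alpha(\tfrac in)-\alpha(\tfrac{i-1}n)\bigr),\qquad
\mu_i=n^2\bigl(\beta(\tfrac in)-\beta(\tfrac{i-1}n)\bigr).
\]

\begin{theorem}\label{t:local}
There is a measurable function $s:\TT\to(0,\infty)^3$ such that
\begin{equation}\label{locallimit}
\frac1{n^2}\sum_v\psi(v/n)\,F(\theta_vAh_n)\longrightarrow
\int_\TT\psi(u)\,\G_{s(u)}(F)\,du\qquad\text{in probability}
\end{equation}
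for every bounded continuous local $F$ and every continuous $\psi$ with compact
support in the interior of $\TT$. Every subsequence has a further subsequence
along which $n^{-2}h_n(n\,\cdot)$ tends uniformly, in probability, to a
deterministic concave function $\hh$. At almost every $u$, each such $\hh$ has
the Hessian of $q_{s(u)}$.
\end{theorem}

The limit \eqref{locallimit} holds along the full sequence. For the shape we
obtain less: we do not exclude that the Hessians of two limits $\hh$ differ by
a singular measure. For GUE sides this question does not arise, by
\cite{Nar2}.

\begin{corollary}\label{c:gue}
Let $\lb$ and $\mu$ be independent, with densities proportional to
$\Delta(\lb)^2e^{-|\lb|^2/(2an)}$ and $\Delta(\mu)^2e^{-|\mu|^2/(2bn)}$, where
$a,b>0$. Let $h_n$ be the random hive with these sides. Then
\eqref{locallimit} holds, with $s$ given by the Hessian of the limit shape.
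\end{corollary}

Theorem~\ref{t:local} and Corollary~\ref{c:gue} are proved in
Section~\ref{s:local}.

\section{Estimates for two consecutive minors}\label{s:minors}

Let $x_1>\dots>x_k$. Let $v\in\C^k$ be a unit vector with nonzero coordinates,
and put $w_i=|v_i|^2$. Let $y_1>\dots>y_{k-1}$ be the spectrum of the
compression of $\diag(x)$ to $v^\perp$, so that $x_j>y_j>x_{j+1}$. Take as a
basis the eigenvectors of the compression, with suitable phases, followed by
$v$. Then $\diag(x)$ takes the bordered form of \cite{ANvM},
\[
\begin{pmatrix}
y_1&&&r_1\\ &\ddots&&\vdots\\ &&y_{k-1}&r_{k-1}\\ r_1&\cdots&r_{k-1}&r_k
\end{pmatrix},\qquad r_1,\dots,r_{k-1}>0 .
\]
Computing $\la v,(\diag(x)-z)^{-1}v\ra$ in both bases gives
\[
\Gamma(z):=\sum_{i=1}^k\frac{w_i}{x_i-z}
=\Bigl(r_k-z-\sum_{j=1}^{k-1}\frac{r_j^2}{y_j-z}\Bigr)^{-1}.
\]
Thus the $y_j$ are the zeros of $\Gamma$. Differentiating $\Gamma$ at $y_j$ and
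$1/\Gamma$ at $x_i$, we find
\begin{equation}\label{residues}
\frac1{r_j^2}=\sum_i\frac{w_i}{(x_i-y_j)^2},\qquad
\frac1{w_i}=1+\sum_j\frac{r_j^2}{(x_i-y_j)^2}.
\end{equation}
Hence
\begin{equation}\label{K}
K_{ji}:=\frac{w_i\,r_j^2}{(x_i-y_j)^2}\quad\text{satisfies}\quad
\sum_iK_{ji}=1,\quad\sum_jK_{ji}=1-w_i\le1 .
\end{equation}
In the diffusion of \cite{ANvM}, $K_{ji}$ is, up to a constant factor, the rate
of covariation of $x_i$ and $y_j$. Below $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{l:energy}
Let $x$ and $v$ vary with velocities $\dot x$ and $\dot v$, and put
$\rho=\max_{j<k}r_j$. Then $\dot y=K\dot x+\zeta$ with
$|\zeta|\le2\rho|\dot v|$. Moreover $|\dot y|\le|\dot x|+|\zeta|$, and
\begin{equation}\label{energy}
\sum_{i,j}K_{ji}(\dot x_i-\dot y_j)^2\le|\dot x|^2-|\dot y|^2+2\la\dot y,\zeta\ra .
\end{equation}
\end{lemma}

\begin{proof}
Put $a_i=|v_i|$ and $O_{ji}=r_ja_i/(x_i-y_j)$. The rows of $O$ have norm $1$ by
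\eqref{residues}. They are orthogonal, because for $j\ne l$
\[
\sum_i\frac{w_i}{(x_i-y_j)(x_i-y_l)}=\frac{\Gamma(y_j)-\Gamma(y_l)}{y_j-y_l}=0 .
\]
Differentiating $\Gamma(y_j)=0$ gives $\dot y=K\dot x+\zeta$ with
$\zeta_j=-2r_j(O\dot a)_j$. Since $|\dot a|\le|\dot v|$, this bounds $\zeta$.
By \eqref{K} and Jensen's inequality, $|K\dot x|\le|\dot x|$. Also by \eqref{K},
the left side of \eqref{energy} is at most
$|\dot x|^2-2\la K\dot x,\dot y\ra+|\dot y|^2$. Now substitute
$K\dot x=\dot y-\zeta$.
\end{proof}

The term $i=j$ of \eqref{energy} controls the velocity of the gap
$d_j=x_j-y_j$ when $K_{jj}$ is not small. The next lemma bounds $K_{jj}$ from
below without any regularity of $x$.

\begin{lemma}\label{l:diag}
Let $S_j=\sum_{i\le j}w_i/(x_i-y_j)$. If $x_1-x_k\le L$ and $0<\delta\le L$,
then
\[
\frac1{K_{jj}}\le\frac{2(d_jS_j)^2}{\min(w_j,w_{j+1})^2}\qquad\text{and}\qquad
\sum_{j:\,d_j\ge\delta}d_jS_j\le1+\log\frac L\delta .
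\]
\end{lemma}

\begin{proof}
Since $\Gamma(y_j)=0$, we also have $S_j=\sum_{i>j}w_i/(y_j-x_i)$. Both sums
have positive terms, so \eqref{residues} gives
\[
\frac1{r_j^2}\le\frac{S_j}{x_j-y_j}+\frac{S_j}{y_j-x_{j+1}}
\le S_j^2\Bigl(\frac1{w_j}+\frac1{w_{j+1}}\Bigr).
\]
As $1/K_{jj}=d_j^2/(w_jr_j^2)$, the first inequality follows.

The sum in the second inequality equals
$\sum_iw_i\sum_j d_j/(x_i-y_j)$, where the inner sum is over $j\ge i$ with
$d_j\ge\delta$. The first term of the inner sum is at most $1$. Each later term
is at most $\int_{y_j}^{x_j}du/(x_i-u)$. These intervals are disjoint, and on
them $\delta\le x_i-u\le L$. Since $\sum w_i=1$, the proof is complete.
\end{proof}

Let $B$ be a unitarily invariant Hermitian matrix with simple spectrum
$\lb\subset[0,L]$. Let $\lb^k$ be the spectrum of its upper left $k\times k$
minor $B_k$. The array $(\lb^k)_{k\le n}$ is uniform on the polytope of
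Gelfand--Tsetlin patterns with top row $\lb$ \cite{Bar}. Given
$\lb^n,\dots,\lb^k$, the matrix $B_k$ is unitarily invariant. So the array can be
generated from independent uniform unit vectors $v^k\in\C^k$, $2\le k\le n$, by
taking $(x,v,y)=(\lb^k,v^k,\lb^{k-1})$ above. Write $\rho_k$ for the value of
$\rho$ at this step. It is a function of the array, and $\rho_k\le L$.

\begin{lemma}\label{l:border}
Outside an event of probability at most $n^{-10}$,
\[
\Theta:=\sum_{k=2}^n\frac{\rho_k^2}k\le\frac{CL^2(\log n)^2}n .
\]
\end{lemma}

\begin{proof}
Let $m=n-k+1$, and let $X$ be the $(k-1)\times m$ block of $B$ to the right of
$B_{k-1}$. If $u_j$ is the $j$th unit eigenvector of $B_{k-1}$, then $r_j$ is the
modulus of the first coordinate of $X^*u_j$. This vector has norm at most $L$,
and its law is invariant under $U(m)$. The first coordinate of a uniform unit
vector in $\C^m$ has squared modulus greater than $t\in(0,1)$ with probability
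$(1-t)^{m-1}$. Therefore $\Prob(r_j^2>aL^2/m)\le e^{-a/2}$ for $a\ge1$. Take
$a=24\log n$, apply a union bound over $j$ and $k$, and use
$\sum_k1/(k(n-k+1))\le C(\log n)/n$.
\end{proof}

\section{The hive as a function of two minor processes}\label{s:conc}

Adding a constant to $\lb$ or to $\mu$ adds a deterministic linear function to
the hive. So we assume $\lb_n=\mu_n=0$. The \emph{increments} of a
Gelfand--Tsetlin pattern are the nonnegative numbers
\[
d^k_j=\lb^k_j-\lb^{k-1}_j\quad(j<k),\qquad d^k_k=\lb^k_k .
\]
The following is a variant of the representation in \cite{NST}, which is
obtained there from the octahedron recurrence. We derive the form we need from
row insertion.

\begin{proposition}\label{p:max}
Take independent uniform Gelfand--Tsetlin patterns with top rows $\lb$ and
$\mu$. For each $v\in\TT_n$, the variable $h(v)$ has the law of a constant plus
the maximum of finitely many sums, each consisting of distinct increments of the
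two patterns.
\end{proposition}

\begin{proof}
First let $\lb,\mu$ be partitions. Integer patterns are semistandard tableaux
$U$ of shape $\lb$ and $V$ of shape $\mu$, with letters at most $n$. The
increment $d^k_j$ is the number of letters $k$ in row $j$.

Row-insert the rows of $U$ into $V$, beginning with row $n$ and ending with
row $1$. Let $\kappa^m$ be the shape after $m$ rows, and put $\nu=\kappa^n$.
Label the boxes of $\kappa^m/\kappa^{m-1}$ by $m$, to get a skew tableau $S$.
By \cite[\S5.1, Propositions 1 and 2]{Ful}, the map $(U,V)\mapsto(V\cdot U,S)$ is
a bijection onto the following pairs: a tableau of some shape $\nu$ with letters
at most $n$, and a skew tableau of shape $\nu/\mu$ which rectifies to the unique
tableau of shape $\lb$ and content $(\lb_n,\dots,\lb_1)$. For a skew tableau of
this content, the last condition is the lattice word condition for the reversed
alphabet:
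\begin{equation}\label{lattice}
\#\{\text{labels $m$ in rows}\ge i\}\le
\#\{\text{labels $m+1$ in rows}\ge i+1\}.
\end{equation}
In particular the label $m$ occurs only in the first $m$ rows.

Define
\begin{equation}\label{hivefromS}
h(i,n-m+i)=\sum_{l\le i}\kappa^m_l+\sum_{l\le n-m}\lb_l,\qquad0\le i\le m\le n .
\end{equation}
This function has sides $\lb,\mu,\nu$. The inequalities
$\kappa^m_i\ge\kappa^{m-1}_i\ge\kappa^m_{i+1}$ are the hive inequalities of types
$0$ and $1$, and \eqref{lattice} are those of type $2$. Conversely, an integer
hive determines $\kappa^m_i$ for $i\le m$, and we put $\kappa^m_i=\mu_i$ for
$i>m$. The one further condition $\kappa^m_m\ge\mu_m$ holds, since
$h(m-1,n)-h(m-1,n-1)\ge\lb_n\ge0$. So \eqref{hivefromS} identifies the tableaux
$S$ with the integer hives. For uniform $U$ and $V$, the probability of a hive
is therefore proportional to the number of tableaux of shape $\nu$, that is, to
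$\prod_{i<j}(\nu_i-\nu_j+j-i)$.

By Greene's theorem \cite{Gre}, $\sum_{l\le i}\kappa^m_l$ is the largest size of
a union of $i$ weakly increasing subsequences of the row word of $V$ followed by
the $m$ inserted rows. A block of equal letters in one row can be taken
entirely as soon as one of its letters is taken. So this number is a maximum of
sums of distinct increments, over a family of index sets that depends only on
$n,i,m$.

For real $\lb,\mu$, apply this to the integer parts of $N\lb,N\mu$, divide by
$N$, and let $N\to\infty$. The lattice measures converge to the stated
densities, since the polytopes have nonempty interior. The formula for $h$ is
continuous and homogeneous, so it passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conc}]
In Proposition~\ref{p:max} replace each increment $d$ by $\max(d,L/n^2)$. The
resulting variable $H$ differs from $h(v)$ by at most $2L$. It is a Lipschitz
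function of the two families of unit vectors which generate the patterns. The
unit sphere of $\C^k$ has spectral gap $2k-1\ge k$. Hence
$\Var H\le\E\|\nabla H\|^2$, where for each family the gradient is taken in the
metric $\sum_kk|\dot v^k|^2$. By symmetry it suffices to treat the family
belonging to $\lb$.

Take a velocity with $\sum_kk|\dot v^k|^2=1$, at a point where all coordinates of
all $v^k$ are nonzero. Then $|\dot H|\le\sum|\dot d^k_j|$, summed over the
increments with $d^k_j\ge L/n^2$. Apply Lemma~\ref{l:energy} at each level, and
call $\zeta^k$ the vector it provides. By the Cauchy--Schwarz inequality,
$\sum_k|\zeta^k|\le2\sqrt\Theta$. Since $\dot\lb^n=0$, iteration of the lemma
and summation of \eqref{energy} give
\begin{equation}\label{twobounds}
\max_k|\dot\lb^k|\le2\sqrt\Theta,\qquad
\sum_k\sum_{j<k}K^k_{jj}\,(\dot d^k_j)^2\le8\Theta .
\end{equation}

Put $\ep=n^{-1/5}$. Among the increments that are at least $L/n^2$, call $d^k_j$
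\emph{good} if $j<k$ and, at level $k$,
\[
\min(w_j,w_{j+1})\ge\ep/n\qquad\text{and}\qquad d_jS_j\le1/(\ep n).
\]
Let $N_k$ be the number of the remaining ones at level $k$, and let
$N=\sum_kN_k\le n^2$. We have $\Prob(w_j<\ep/n)\le\ep$. By Lemma~\ref{l:diag},
the second condition fails for at most $\ep n(1+2\log n)$ indices at each level.
Thus $\E N\le C\ep n^2\log n$.

For a good increment, $1/K^k_{jj}\le2\ep^{-4}$ by Lemma~\ref{l:diag}. By the
second bound in \eqref{twobounds}, the good increments contribute at most
$4n\ep^{-2}\sqrt\Theta$ to $|\dot H|$. By the first bound, the remaining ones
contribute at most $4\sqrt\Theta\sum_k\sqrt{N_k}\le4\sqrt{\Theta nN}$. So the
squared gradient is at most
\[
32\,\Theta\,(n^2\ep^{-4}+nN).
\]
On the exceptional event of Lemma~\ref{l:border} this is at most $CL^2n^4$.
Taking expectations, we get
\[
\Var H\le CL^2(\log n)^2\bigl(n\ep^{-4}+\ep n^2\log n\bigr)
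\le CL^2n^{9/5}(\log n)^3.\qedhere
\]
\end{proof}

\section{Pressure and three consecutive rows}\label{s:pressure}

For a finite set $\Lambda$, let $E_\Lambda$ be the set of edges whose rhombus
meets $\Lambda$. For a positive slack field put
\[
Q_\Lambda(\xi)=\{g\in\R^\Lambda:\ \xi+Ag\ge0\}.
\]
This polytope contains $0$ in its interior. It is bounded, because
$\sum_e(Ag)_e=0$ and $A$ is injective on $\R^\Lambda$. For $e\in E_\Lambda$ let
$F_e$ be the face on which the slack of $e$ vanishes, and let $a_e$ be the
gradient of $g\mapsto(Ag)_e$. Define
\[
\ell^\Lambda_e=\frac{\vol_{|\Lambda|-1}F_e}{|a_e|\,\vol Q_\Lambda}.
\]
The random hives below are uniform on a neighbourhood of $\Lambda$. Distinct
edges of $E_\Lambda$ then have distinct slacks almost surely, so no facet is
counted twice. The divergence theorem for the radial field centred at $g$ gives
\begin{equation}\label{virial}
\sum_{e\in E_\Lambda}\ell^\Lambda_e\,(\xi+Ag)_e=|\Lambda|
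\qquad\text{for every }g\in\R^\Lambda .
\end{equation}
If the hive is uniform on $\Lambda'\supset\Lambda$, Fubini's theorem gives
\begin{equation}\label{fubini}
\ell^{\Lambda'}_e=\E\bigl[\ell^\Lambda_e\bigm|\xi\bmod A(\R^{\Lambda'})\bigr],
\qquad e\in E_\Lambda .
\end{equation}
So the \emph{pressure} $p_e=\E\ell^\Lambda_e$ does not depend on $\Lambda$.

Choose an end $v$ of each edge $e$, in a translation invariant way, and write
$\tau_e=\ell^{\{v\}}_e$. Explicitly, $\tau_e=1/I_v$ if $e$ has the strictly
smallest slack among the six edges at $v$, and $\tau_e=0$ otherwise. This is a
lower semicontinuous local function of $\xi$. Also
$\E I_v^{-1}=\sum_{e\ni v}p_e$. Hence a Gibbs state has a finite pressure vector
$p=(p_0,p_1,p_2)$.

\begin{lemma}\label{l:positive}
For every Gibbs state, $p_0,p_1,p_2>0$.
\end{lemma}

\begin{proof}
Automorphisms of the lattice permute the types, so it suffices to treat $p_0$.
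Suppose $p_0=0$. Then almost surely no $Q_\Lambda$ has a facet of type $0$. So
for finitely supported changes of $h$, the interlacing inequalities
\eqref{interlace} imply those of type $0$.

Change $h$ by a function $g(j)$ on the row $k=0$ only. Then $x^0_j$ changes by
$g(j)-g(j-1)$, and the other rows stay fixed. Each slack \eqref{interlace}
contains at most one of the $x^0_j$. Let $\delta_j>0$ be the smallest of the four
slacks containing $x^0_j$. Interlacing is preserved whenever
$|g(j)-g(j-1)|\le\delta_j$ for all $j$. The sequence $\delta_j$ is stationary,
so its sum diverges in both directions. Thus we can choose $g$ finitely
supported, with $g(0)=g(1)$ as negative as we like. The slack of the edge from
$(0,0)$ to $(1,0)$ then becomes negative, a contradiction.
\end{proof}

We shall use the following theorem of Brenier and Caffarelli \cite{Bre,Caf}.
For convex bodies $Q,Q'\subset\R^D$ there is a smooth diffeomorphism $T$ between
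their interiors which carries the uniform law to the uniform law, and whose
derivative is symmetric and positive definite. It is the optimal transport map
for the quadratic cost.

\begin{proposition}\label{p:key}
Let $\G,\G'$ be Gibbs states with means $s,s'$ and pressures $p,p'$. Then
\[
\la p,s'\ra+\la p',s\ra\ge2,
\]
and equality implies $\G=\G'$.
\end{proposition}

\begin{proof}
\textbf{(i)} \emph{The inequality.} Let $\Lambda$ be a square with $D=R^2$
vertices. Take independent samples $\xi$ and $\xi'$. Let $T$ be the transport
map from $Q=Q_\Lambda(\xi)$ to $Q'=Q_\Lambda(\xi')$, let $g$ be uniform in $Q$,
and let $J=\nabla T(g)$. Write $m_e$ and $m'_e$ for the minima of the slack of
$e$ over $Q$ and over $Q'$.

The outer normal of $Q$ on $F_e$ is $-a_e/|a_e|$, and
$-(AT)_e\le\xi'_e-m'_e$ throughout the interior of $Q$. Apply the divergence
theorem to $T$ on $tQ$ and let $t\uparrow1$. This gives
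\[
\E[\Tr J\mid\xi,\xi']\le\sum_{e\in E_\Lambda}\ell^\Lambda_e(\xi)\,(\xi'_e-m'_e).
\]
Add the corresponding inequality for $T^{-1}$, and take expectations using
independence. There are $D+O(R)$ edges of each type in $E_\Lambda$, so
\begin{multline}\label{deficit}
\E\Tr(J+J^{-1}-2)+\sum_{e\in E_\Lambda}\bigl(p_e\,\E m'_e+p'_e\,\E m_e\bigr)\\
\le D\bigl(\la p,s'\ra+\la p',s\ra-2\bigr)+O(R).
\end{multline}
All terms on the left are nonnegative. Letting $R\to\infty$ proves the
inequality.

\smallskip
\textbf{(ii)} \emph{Consequences of equality.} Now suppose that equality holds,
so that the right side of \eqref{deficit} is $O(R)$. Let $\Lambda_r(e)$ be the
square of radius $r$ centred at the chosen end of $e$. Let $m^{(r)}_e(\xi)$ be
the minimum of the slack of $e$ over $Q_{\Lambda_r(e)}(\xi)$. If $r\ge R+2$ and
$e\in E_\Lambda$, then $m^{(r)}_e\le m_e$. Lemma~\ref{l:positive},
\eqref{deficit} and translation invariance give
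\begin{equation}\label{flexible}
\E\,m^{(r)}_e=O(1/r).
\end{equation}
In words, every slack can be made small by a local change of the hive.

Next, $|t-1|=\sqrt t\,(t+t^{-1}-2)^{1/2}$ for $t>0$, and $\E\Tr J=O(R^2)$. By the
Cauchy--Schwarz inequality, the trace norm satisfies
\begin{equation}\label{tracenorm}
\E\|J-1\|_1=O(R^{3/2}).
\end{equation}

\smallskip
\textbf{(iii)} \emph{The coupling.} The fields $\eta=\xi+Ag$ and
$\eta'=\xi'+AT(g)$ have laws $\G$ and $\G'$. Regard $\phi_e=\eta'_e-\eta_e$ as a
function of $g$. Its gradient is the row $e$ of $A(J-1)$. Fix $r$, consider the
edges with $\Lambda_r(e)\subset\Lambda$, and let $\nabla_r$ be the gradient in
the variables of $\Lambda_r(e)$. For any matrix $X$ indexed by $\Lambda$ and any
fixed $z\in\Z^2$, we have $\sum_v|X_{v,v+z}|\le\|X\|_1$. So \eqref{tracenorm}
gives
\begin{equation}\label{gradsmall}
\frac1D\sum_e\E|\nabla_r\phi_e|=O_r(R^{-1/2}).
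\end{equation}

Fix $e$ and $\delta>0$. Condition on $\xi$, $\xi'$ and the values of $g$ outside
$\Lambda_r(e)$, and denote the conditional law by $\Prob_*$. Then $g$ is uniform
on a translate $Q_*$ of $Q_{\Lambda_r(e)}(\eta)$, of dimension $d=(2r+1)^2$. Let
$\tilde g$ be a conditionally independent copy of $g$. For $0\le t\le1$, the
point $tg+(1-t)\tilde g$ has density at most $2^d/\vol Q_*$. Therefore
\[
\E_*|\phi_e(g)-\phi_e(\tilde g)|\le2^d\diam(Q_*)\,\E_*|\nabla_r\phi_e| .
\]
Write $m=m^{(r)}_e(\eta)$ and $\vartheta=\Prob_*(\eta_e\le m+\delta)>0$. Since
$\eta'_e\ge0$, we have $\phi_e(\tilde g)\ge-m-\delta$ with probability at least
$\vartheta$. It follows that
\[
\Prob_*(\phi_e<-m-2\delta)\le
\frac{2^d\diam Q_*}{\delta\,\vartheta}\;\E_*|\nabla_r\phi_e| .
\]
The factor in front is a finite local function of $\eta$. Its law depends only
on $r$, $\delta$ and the type of $e$. Truncating it and using
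\eqref{gradsmall}, we get
\[
\frac1D\sum_e\Prob\bigl(\eta'_e<\eta_e-m^{(r)}_e(\eta)-2\delta\bigr)
\longrightarrow0\qquad(R\to\infty).
\]
Now let $r\to\infty$ and use \eqref{flexible}. Then exchange the two states,
replacing $T$ by $T^{-1}$. We conclude that for every $\delta>0$
\[
\frac1D\sum_{e\in E_\Lambda}\Prob(|\eta_e-\eta'_e|>3\delta)\longrightarrow0 .
\]
For a bounded Lipschitz local function $F$, the difference $\G(F)-\G'(F)$ equals
the average of $\E[F(\theta_v\eta)-F(\theta_v\eta')]$ over $v\in\Lambda$. This
tends to $0$, so $\G=\G'$.
\end{proof}

\begin{corollary}\label{c:unique}
Let $s\in[0,\infty)^3$. At most one Gibbs state has mean at most $s$ in each
coordinate and satisfies $\la p,s\ra\le1$. Such a state has mean $s$, satisfies
$\la p,s\ra=1$, and is ergodic.
\end{corollary}

\begin{proof}
Let $\bar s\le s$ be the mean. Proposition~\ref{p:key} with $\G'=\G$ gives
$1\le\la p,\bar s\ra\le\la p,s\ra\le1$. By Lemma~\ref{l:positive}, $\bar s=s$.
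Two such states give equality in Proposition~\ref{p:key}, so they coincide.

Up to null sets, the invariant events are generated by limits of spatial
averages of bounded local functions. These limits are unaffected by finitely
supported changes. So if an invariant event has probability $t\in(0,1)$,
conditioning on it and on its complement gives two Gibbs states. Call their
parameters $(s^1,p^1)$ and $(s^2,p^2)$. Then
\[
\la p,s\ra=t^2\la p^1,s^1\ra+(1-t)^2\la p^2,s^2\ra
+t(1-t)\bigl(\la p^1,s^2\ra+\la p^2,s^1\ra\bigr).
\]
The two states are distinct, so the right side exceeds $1$ by
Proposition~\ref{p:key}. This is a contradiction.
\end{proof}

\section{Gibbs states and the surface tension}\label{s:gibbs}

Consider a sequence of random hives and of sets $\Lambda$ of side $R\to\infty$.
Here $\Lambda$ is either a torus, or a square on a neighbourhood of which the
hive is uniform. The \emph{averaged law} is the law of $\theta_v\xi$ for an
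independent uniform $v\in\Lambda$. We shall assume that
\begin{equation}\label{pressurebound}
\sum_{e\in E_\Lambda}p_e=O(R^2).
\end{equation}

\begin{lemma}\label{l:closed}
Assume \eqref{pressurebound}. Suppose that for each type $i$ the average slack
over $E_\Lambda$ is at most $s_i+o(1)$, either in expectation or with
probability tending to $1$. Then the averaged laws are tight, and each limit is
a Gibbs state with mean at most $s$. Its pressure of type $i$ is at most the
lower limit, along the subsequence, of the average pressures of type $i$.
\end{lemma}

\begin{proof}
Tightness and the bound on the mean follow by applying the hypothesis to
$\min(\xi_e,M)$ for large $M$. A limit is translation invariant. It is carried
by slack fields, because $h$ is recovered linearly from $\xi$ and its values on
one triangle.

Conditioning on everything except $h(v)$, for an end $v$ of $e$, gives
$\Prob(\xi_e<\delta)\le\delta\,\E I_v^{-1}$. By \eqref{pressurebound}, the limit
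has strictly positive slacks. For such a law, uniformity on all finite sets is
equivalent to the identities $\E F(\xi)=\E F(\xi+Ag)$. Here $g$ is finitely
supported, and $F$ is a bounded continuous local function which vanishes unless
$\xi_e>0$ and $(\xi-Ag)_e>0$ for all $e$ in the support of $Ag$. These identities
pass to the limit. The bound on the pressure follows from the lower
semicontinuity of $\tau_e$.
\end{proof}

If the averaged laws tend to an ergodic law $\G$, then for bounded continuous
local $F$
\begin{equation}\label{lln}
\E\Bigl|\frac1{|\Lambda|}\sum_{v\in\Lambda}F(\theta_v\xi)-\G(F)\Bigr|
\longrightarrow0 .
\end{equation}
To see this, replace $F$ by its average over a fixed large square, use the
triangle inequality, and apply the ergodic theorem to $\G$.

\begin{lemma}\label{l:quadratic}
Let the sets $\Lambda$ be squares, assume \eqref{pressurebound}, and let
$s\in[0,\infty)^3$. Suppose that, after subtraction of a random affine function,
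$f=h-q_s$ satisfies $R^{-2}\max|f|\to0$ in probability on the concentric square
of side $2R$. Then the averaged laws converge to a Gibbs state with mean $s$ and
$\la p,s\ra=1$. In particular $s\in(0,\infty)^3$.
\end{lemma}

\begin{proof}
Sum $Af=\xi-s$ by parts against smooth functions of $v/R$, and use $\xi\ge0$.
This shows that the average slacks tend to $s$ in probability, so
Lemma~\ref{l:closed} applies. By Corollary~\ref{c:unique}, it remains to prove
that every limit $\G$ satisfies $\la p,s\ra\le1$.

Along lattice lines $h$ is concave, so the second differences of $f$ are bounded
above. Together with $\max|f|=o(R^2)$, this shows that the first differences of
$f$ are uniformly $o(R)$ near $\Lambda$, in probability. Let $0\le\chi\le1$ be
a fixed smooth function rescaled to $\Lambda$, supported in $\Lambda$ and equal
to $1$ outside a fraction $\delta$ of it. Let $\chi_e$ be its value at the
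chosen end of $e$. Each slack is a mixed second difference, so the Leibniz rule
gives
\[
\bigl(\xi-A(\chi f)\bigr)_e=(1-\chi_e)\xi_e+\chi_es_e+o(1),
\]
uniformly in $e$ and in probability. Let $\Omega$ be the event that all these
errors are at most $\delta$ in absolute value. On $\Omega$, identity
\eqref{virial} with $g=-\chi f$ yields
\[
|\Lambda|\ge\sum_{e\in E_\Lambda}\ell^\Lambda_e\,(\chi_es_e-\delta).
\]
If $\chi_e\ne0$, then \eqref{fubini} gives
$\E[\ell^\Lambda_e1_\Omega]\ge\E\min(\tau_e,M)-M\,\Prob(\Omega^c)$ for every $M$.
Take expectations on $\Omega$, divide by $|\Lambda|$ and use
\eqref{pressurebound}. In the limit, with $e_i$ an edge of type $i$,
\[
\sum_is_i\,\G\bigl(\min(\tau_{e_i},M)\bigr)\le1+C\delta(1+M).
\]
Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gibbs}]
\emph{Existence and periodic hives.} Let $s^n\to s\in(0,\infty)^3$, and let $g$
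be uniform in $\Pi_n(s^n)$. The field $s^n+Ag$ is translation invariant with
mean $s^n$. By Fubini's theorem its pressure $p^n_e$ is the number $\ell_e$ for
the polytope $\Pi_n(s^n)$ itself. So, as in \eqref{virial},
\begin{equation}\label{torus}
\la p^n,s^n\ra=1-n^{-2},\qquad\text{and}\qquad
p^n=n^{-2}\,\nabla\log\vol\Pi_n(s^n),
\end{equation}
the second identity being the first variation of the volume of a polytope.

Pass to a subsequence on which $p^n\to p^*$ and the laws converge. By
Lemma~\ref{l:closed}, the limit is a Gibbs state with mean at most $s$ and
pressure $p\le p^*$. Since $\la p^*,s\ra=1$, Corollary~\ref{c:unique} applies.
The limit is thus ergodic, has mean $s$, and does not depend on the
subsequence; moreover $p=p^*$. Call it $\G_s$, and its pressure $p(s)$.

Now take $s^n=s$. The slacks are uniformly integrable, because their means
agree with those of the limit. By \eqref{lln}, the averages of $Ag$ of each type
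over macroscopic squares tend to $0$ in $L^1$. The functions $n^{-2}g(n\,\cdot)$
have mean zero. They are uniformly Lipschitz, being periodic with second
differences bounded above. Every limit in law is carried by periodic functions
with zero Hessian and zero mean, that is, by $0$. This proves (ii).

\emph{Uniqueness.} Let $\G$ be an ergodic Gibbs state with mean $s$. By the
ergodic theorem, the distributional Hessians of the concave functions
$R^{-2}h(R\,\cdot)$ tend almost surely to that of $q_s$. After subtraction of
affine functions, these functions tend to $q_s$ as distributions, and hence
locally uniformly by concavity. So Lemma~\ref{l:quadratic} applies. All the
averaged laws equal $\G$, and therefore $\G=\G_s$. This proves (i).

\emph{The surface tension.} We have shown that $p^n\to p(s)$ whenever
$s^n\to s$. So $p$ is continuous, and the gradients in \eqref{torus} converge to
it locally uniformly. Hence $\sigma$ is continuously differentiable, with
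$\nabla\sigma=-p$. It is strictly decreasing by Lemma~\ref{l:positive}. For
$s\ne s'$, Proposition~\ref{p:key} gives
\[
\la\nabla\sigma(s)-\nabla\sigma(s'),\,s-s'\ra=\la p(s),s'\ra+\la p(s'),s\ra-2>0,
\]
so $\sigma$ is strictly convex.
\end{proof}

\section{The local statistics of a hive with two given sides}\label{s:local}

The random hive with sides $\lb,\mu$ is uniform on the interior vertices of
$\TT_n$. In this section, sums over $e$ run over the edges at distance at least
$5$ from the boundary.

\begin{lemma}\label{l:test}
Let $h^*$ be any hive with sides $\lb,\mu$, and let $\nu^*$ be its third side.
Then
\[
\sum_ep_e\,(Ah^*)_e+\E\sum_{i<j}\frac{\nu^*_i-\nu^*_j}{\nu_i-\nu_j}\le n(n-1).
\]
\end{lemma}

\begin{proof}
On the polytope of hives with sides $\lb,\mu$, the vector field
$\Delta(\nu)(h-h^*)$ has divergence
\[
\Delta(\nu)\Bigl[\binom n2+\sum_{i<j}
\Bigl(1-\frac{\nu^*_i-\nu^*_j}{\nu_i-\nu_j}\Bigr)\Bigr].
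\]
Its outward flux through every facet is nonnegative. After division by
$\int\Delta(\nu)$, the flux through the facet of $e$ is $p_e(Ah^*)_e$. The
divergence theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
\textbf{(i)} \emph{Subsequential limits.} By interlacing, the horizontal
differences of a hive lie in $[\mu_n,\mu_1]$. Likewise the vertical ones lie in
$[\lb_n,\lb_1]$. So the functions $n^{-2}h_n(n\,\cdot)$ are uniformly Lipschitz,
and their expectations converge uniformly along a subsequence, say to $\hh$. By
Theorem~\ref{t:conc}, $n^{-2}h_n(n\,\cdot)\to\hh$ uniformly, in probability.

Apply Lemma~\ref{l:test} to the hive \eqref{interior}. Its slacks are at least
$c/2$, and the gaps of its third side are at least $c$. We get
$\sum_ep_e=O(n^2)$. Passing to a further subsequence, we may assume that the
measures $n^{-2}\sum_ep_e\delta_{e/n}$ converge to a finite measure $\varpi$.
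Put $\gamma(x)=\frac d{dx}\hh(x,x)$. By concavity,
$\nu_{\lceil nx\rceil}/n\to\gamma(x)$ in probability for almost every $x$. The
same application of Lemma~\ref{l:test}, with Fatou's lemma, gives
\[
\iint_{x<y}\frac{y-x}{\gamma(x)-\gamma(y)}\,dx\,dy<\infty .
\]
So $\gamma$ is strictly decreasing.

\smallskip
\textbf{(ii)} \emph{The local limit.} By Alexandrov's theorem, $\hh$ has a
second order Taylor expansion at almost every $u$. Write its quadratic part as
$q_{s(u)}$. The hive inequalities, summed over parallelograms, pass to the
limit. Hence $\hh$ satisfies them for rhombi of every size, and
$s(u)\in[0,\infty)^3$. At almost every $u$, the measure $\varpi$ also has finite
upper density. Fix an interior point with both properties, and let
$\Lambda(u,\ep,n)$ be the square of side $\ep n$ centred at $nu$.

For any sequence $\ep\to0$, these squares satisfy the hypotheses of
Lemma~\ref{l:quadratic}, provided that $n$ tends to infinity fast enough along
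our subsequence. That lemma and \eqref{lln} show that $s(u)\in(0,\infty)^3$ and
\[
\lim_{\ep\to0}\limsup_{n}\ \E\Bigl|\frac1{|\Lambda(u,\ep,n)|}
\sum_{v\in\Lambda(u,\ep,n)}F(\theta_vAh_n)-\G_{s(u)}(F)\Bigr|=0 .
\]
The left side of \eqref{locallimit} is the integral of $\psi(u)$ times the
average over $\Lambda(u,\ep,n)$, up to an error which vanishes as $n\to\infty$
and then $\ep\to0$. Since $F$ is bounded, \eqref{locallimit} follows along the
subsequence.

\smallskip
\textbf{(iii)} \emph{Independence of the subsequence.} Let
$\tilde\hh,\tilde s,\tilde\gamma$ come from a second subsequence. For every $n$,
the function $h^*(v)=n^2\tilde\hh(v/n)$ is a hive with exactly the sides
$\lb,\mu$. Its slacks near $nu$ tend to $\tilde s(u)$ for almost every $u$.

Let $0\le F\le\tau_{e_i}$ be bounded, continuous and local, where $e_i$ is the
edge of type $i$ whose chosen end is the origin. The pressure of $v+e_i$ is at
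least $\E F(\theta_vAh_n)$. Along the first subsequence, this bounded function
of $u=v/n$ converges weakly to $\G_{s(u)}(F)$, by (ii). Insert this in
Lemma~\ref{l:test}, with the slacks of $h^*$ truncated at a level $M$. Let
$n\to\infty$, then $M\to\infty$ and $F\uparrow\tau_{e_i}$. With Fatou's lemma for
the second term, we obtain
\[
\int_\TT\la p(s(u)),\tilde s(u)\ra\,du
+\iint_{x<y}\frac{\tilde\gamma(x)-\tilde\gamma(y)}{\gamma(x)-\gamma(y)}\,dx\,dy\le1 .
\]
Add the inequality with the two subsequences exchanged. Since $t+1/t\ge2$, the
two double integrals add up to at least $1$. As $\TT$ has area $1/2$,
\[
\int_\TT\bigl(\la p(s(u)),\tilde s(u)\ra+\la p(\tilde s(u)),s(u)\ra-2\bigr)\,du\le0 .
\]
By Proposition~\ref{p:key}, $s=\tilde s$ almost everywhere. So the limit in
\eqref{locallimit} is the same for all subsequences, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gue}]
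The main theorem of \cite{Nar2} states that $n^{-2}h_n(n\,\cdot)$ converges in
probability to a deterministic function $\hh$. By concavity the convergence is
locally uniform in the interior of $\TT$. Step (ii) above uses only this
convergence and the bound $\sum_ep_e=O(n^2)$, which we now check.

By the bijection in Proposition~\ref{p:max}, the integral of $\Delta(\nu)$ over
the hives with sides $\lb,\mu$ is proportional to $\Delta(\lb)\Delta(\mu)$. So on
the cone of all hives on $\TT_n$, the density of $h_n$ is proportional to
\[
W=\Delta(\lb)\Delta(\mu)\Delta(\nu)\,
\exp\Bigl(-\frac{|\lb|^2}{2an}-\frac{|\mu|^2}{2bn}\Bigr).
\]
Repeat the proof of Lemma~\ref{l:test} for the field $W\cdot(h-h^*)$ with
$h^*=q_{(1,1,1)}$. The entries of the sides $\lb^*,\mu^*$ of $h^*$ are $O(n)$.
Since $\la\lb,\lb^*-\lb\ra\le|\lb^*|^2/4$, and likewise for $\mu$, we get
\[
\sum_ep_e\le|\TT_n|+3\binom n2+\frac{|\lb^*|^2}{4an}+\frac{|\mu^*|^2}{4bn}
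=O(n^2).\qedhere
\]
\end{proof}

\begin{thebibliography}{ANvM14}

\bibitem[ANvM14]{ANvM} M.~Adler, E.~Nordenstam and P.~van Moerbeke.
Consecutive minors for Dyson's Brownian motions.
\emph{Stochastic Process. Appl.} 124, 2014.

\bibitem[Bar01]{Bar} Yu.~Baryshnikov. GUEs and queues.
\emph{Probab. Theory Related Fields} 119, 2001.

\bibitem[Bre91]{Bre} Y.~Brenier. Polar factorization and monotone
rearrangement of vector-valued functions.
\emph{Comm. Pure Appl. Math.} 44, 1991.

\bibitem[Caf92]{Caf} L.~Caffarelli. The regularity of mappings with a convex
potential. \emph{J. Amer. Math. Soc.} 5, 1992.

\bibitem[CZ18]{CZ} R.~Coquereaux and J.-B.~Zuber. From orbital measures to
Littlewood--Richardson coefficients and hive polytopes.
\emph{Ann. Inst. Henri Poincar\'e D} 5, 2018.

\bibitem[FMP10]{FMP} A.~Figalli, F.~Maggi and A.~Pratelli. A mass
transportation approach to quantitative isoperimetric inequalities.
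\emph{Invent. Math.} 182, 2010.

\bibitem[FS97]{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the
Ginzburg--Landau $\nabla\phi$ interface model.
\emph{Comm. Math. Phys.} 185, 1997.

\bibitem[Ful97]{Ful} W.~Fulton. \emph{Young tableaux}.
Cambridge University Press, 1997.

\bibitem[GN24]{GN} A.~Gangopadhyay and H.~Narayanan. On the randomized Horn
problem and the surface tension of hives. Preprint, 2024.

\bibitem[Gre74]{Gre} C.~Greene. An extension of Schensted's theorem.
\emph{Adv. Math.} 14, 1974.

\bibitem[KT99]{KT} A.~Knutson and T.~Tao. The honeycomb model of
$GL_n(\C)$ tensor products I: Proof of the saturation conjecture.
\emph{J. Amer. Math. Soc.} 12, 1999.

\bibitem[Nar20]{Nar1} H.~Narayanan. Random discrete concave functions on an
equilateral lattice with periodic Hessians. Preprint, 2020.

\bibitem[Nar25]{Nar2} H.~Narayanan. On the limit of random hives with GUE
boundary conditions. Preprint, 2025.

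\bibitem[NS24]{NS} H.~Narayanan and S.~Sheffield. Large deviations for random
hives and the spectrum of the sum of two random matrices.
\emph{Ann. Probab.} 52, 2024.

\bibitem[NST24]{NST} H.~Narayanan, S.~Sheffield and T.~Tao. Sums of GUE
matrices and concentration of hives from correlation decay of eigengaps.
\emph{Probab. Theory Related Fields} 190, 2024.

\bibitem[NV21]{NV} J.~Najnudel and B.~Vir\'ag. The bead process for beta
ensembles. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem[Per03]{Per} R.~Pereira. Differentiators and the geometry of
polynomials. \emph{J. Math. Anal. Appl.} 285, 2003.

\bibitem[She05]{She} S.~Sheffield. Random surfaces.
\emph{Ast\'erisque} 304, 2005.

\end{thebibliography}
\end{document}
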